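\documentclass[11pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\nH}{\nabla_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vk}{\varkappa}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Br}{\mathcal B}
\newcommand{\Gc}{\mathcal G}
\newcommand{\PP}{\mathbb P_0}
\newcommand{\dn}{\mathsf d}
\newcommand{\up}{\mathsf u}
\newcommand{\Ts}{\mathcal T^*}

\begin{document}
\title{Finite-Time Blow-Up for the Three-Dimensional Viscous Primitive Equations in a Basin Whose Depth Vanishes at One Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional primitive equations with full viscosity have global strong solutions in every smooth basin whose depth is bounded from below. We show that global regularity fails for basins that degenerate at a single point. We construct a bounded basin, smooth away from one boundary point where the depth vanishes linearly, and a strong solution that blows up there in finite time. The viscosity is constant, the bottom and the walls are no-slip, and no force acts after an initial smooth stirring. The basin is a self-similar network of channels. Suitably placed islands turn some of the channels into circuit breakers, and each generation of the network passes a shorter and stronger pressure pulse to the next.
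\end{abstract}

\section{Introduction}

The primitive equations govern oceanic and atmospheric flows in hydrostatic balance and form the dynamical core of general circulation models; see \cite{Ped,Val}. We consider them with full viscosity in a basin
\[
\Omega=\{(x,z):x\in M,\ -h(x)<z<0\},
\]
where $M\subset\mathbb R^2$ is a bounded domain. The surface, the bottom and the vertical walls are denoted by $\Gamma_t$, $\Gamma_b$ and $\Gamma_s$. The temperature $T\equiv0$ solves the temperature equation for every choice of thermal diffusion, so it suffices to produce a singularity for the isothermal system
\begin{gather}
\partial_tv+(v\cdot\nH)v+w\partial_zv+\nH p-\Delta v+f_0k\times v=F,\label{PE}\\
\partial_zp=0,\qquad \nH\cdot v+\partial_zw=0,\\
\partial_zv=0,\ w=0\ \text{ on }\Gamma_t,\qquad w=0\ \text{ on }\Gamma_b,\qquad v=0\ \text{ on }\Gamma_b\cup\Gamma_s.\label{BC}
\end{gather}
Here $v$ is the horizontal velocity, $p$ the pressure and $f_0$ the Coriolis parameter. The vertical velocity is $w=w(v)=-\int_{-h}^z\nH\cdot v\,dz'$. We write
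\[
B(v,v')=(v\cdot\nH)v'+w(v)\partial_zv',\qquad |g|_z=\Big(\int_{-h}^0|g|^2dz\Big)^{1/2},
\]
and $V$ is the space of $v\in H^1(\Omega)^2$ that vanish on $\Gamma_b\cup\Gamma_s$ and satisfy $\nH\cdot\int_{-h}^0v\,dz=0$.

Global weak solutions go back to Lions, Temam and Wang \cite{LTW}, and local strong solutions to Guill\'en-Gonz\'alez, Masmoudi and Rodr\'iguez-Bellido \cite{GMR}. Cao and Titi \cite{CT} proved that strong solutions are global for arbitrarily large data; see also Kobelkov \cite{Kob} and Hieber and Kashiwabara \cite{HK}. Kukavica and Ziane \cite{KZ} treated the conditions \eqref{BC} and a varying bottom, and Kashiwabara \cite{Kas} obtained single exponential bounds. Global regularity survives the removal of much of the dissipation \cite{CLT1,CLT2}. Most recently, Wang and Ziane \cite{WZ} proved it over a varying bottom with thermal diffusion acting only along terrain-following layers. Singularities are known for the inviscid equations \cite{CINT,Wong}.

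All these regularity results assume $h\ge h_*>0$. A real basin does not satisfy this hypothesis, and the existence of weak solutions does not require it \cite{AG}. For the two-dimensional lake equations it was removed by Bresch and M\'etivier \cite{BM}. It is therefore natural to ask whether global regularity is a property of the viscous primitive equations themselves, valid in any basin, as it is for the two-dimensional Navier--Stokes equations.

We show that it is not. Theorem~\ref{main} gives a bounded basin with $h(x)\approx|x|$, smooth away from the origin, in which a strong solution of the unforced equations blows up in finite time. To our knowledge this is the first singularity for the incompressible primitive equations with full dissipation. The coast of our basin has infinitely many components, which accumulate at the origin. We do not decide whether blow-up can occur on a plane beach.

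The equations with $f_0=0$ are invariant under the scaling in which length, time, volume flux and pressure are multiplied by $\lambda$, $\lambda^2$, $\lambda$ and $\lambda^{-2}$. Energy is multiplied by $\lambda$. A cascade toward a point of zero depth can thus afford to waste most of its energy at each step, but it must compress the remainder in time and raise its pressure. We achieve this as in pulsed-power engineering: two inductors are charged in parallel and discharged in series when two breakers open. Flux plays the role of current and pressure that of voltage. A wide channel is an inductor, and a bundle of narrow channels is a resistor. The breaker is a channel in which fluid runs along low-friction lanes until, above a threshold, a weak nonlinear cross-flow sweeps it into rows of islands.

The idea of a self-replicating fluid circuit is due to Tao \cite{Tao}, who realized it for an averaged Navier--Stokes nonlinearity. Here the nonlinearity is the true one and the circuit is built into the domain. We also use the Brinkman limit of Cioranescu and Murat \cite{CM} and Allaire \cite{All}, Kato's boundary corrector \cite{Kato}, the lamination method of homogenization theory, and Saint-Venant estimates in the spirit of \cite{LS}. Reductions of viscous flow in tube structures to graphs appear in \cite{PP}. The construction is independent of the recently reported blow-up for the forced Navier--Stokes equations (see the account in \cite{GY}).

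The paper is organized as follows. Section~\ref{s2} states the main theorem and analyzes a model circuit. Section~\ref{s3} constructs its components from periodic channels. Section~\ref{s4} shows that a network of long channels obeys Kirchhoff's laws, uniformly in the number of generations. Section~\ref{s5} completes the proof. Appendix~\ref{aA} contains analytic tools, and Appendix~\ref{aB} the a priori estimate for a periodic channel.

\section{The Blow-Up Theorem and a Model Circuit}\label{s2}

\begin{definition}[Strong solution]
A strong solution on $[0,\tau]$ is a solution of \eqref{PE}--\eqref{BC} with $v\in L^\infty(0,\tau;V)\cap L^2(0,\tau;H^2(\Omega))$ and $\partial_tv,\nH p\in L^2(0,\tau;L^2(\Omega))$.
\end{definition}

\begin{theorem}\label{main}
Let $f_0\in\mathbb R$. There exist
\begin{itemize}
\item a bounded domain $M$ with $0\in\partial M$, whose boundary is smooth away from $0$;
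\item a depth $h\in C^\infty(\overline M\setminus\{0\})$ with $C^{-1}|x|\le h\le C|x|$ and $|\nH h|\le1$;
\item a time $\Ts<\infty$ and a force $F\in C_c^\infty\big((\overline M\setminus\{0\})\times(0,\Ts)\big)$,
\end{itemize}
such that \eqref{PE}--\eqref{BC} with $v(0)=0$ has a unique strong solution on $[0,\tau]$ for each $\tau<\Ts$, and along a sequence $\tau_k\uparrow\Ts$,
\[
\|\nabla v(\tau_k)\|_{L^2}\ge C^{-1}(\Ts-\tau_k)^{-1/4},\qquad
\|v(\tau_k)\|_{L^\infty}\ge C^{-1}(\Ts-\tau_k)^{-1/2}.
\]
In particular, there is $v_0\in V\cap H^2(\Omega)$ whose strong solution with $F=0$ blows up in finite time.
\end{theorem}

The proof is completed in Section~\ref{s5}. The rest of this section describes the cascade that the fluid will follow.

A \emph{signal} is a function of time that vanishes for negative times. Its norms in $L^2$, $H^{3/4}$ and $H^1$ over $(-\infty,t]$, where $t$ is the current time, are denoted by $\|\cdot\|$, $\|\cdot\|_*$ and $\|\cdot\|_1$. Recall that $H^{3/4}\subset C^{1/4}$. No constant in this paper depends on $t$.

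Let $\lambda>0$ be a small absolute constant. Signals of stage $k$ are measured in the units $\lambda^{2k}$, $\lambda^k$ and $\lambda^{-2k}$ for time, current and voltage. Passing a voltage one stage down, or a current one stage up, is the change of units
\[
(\dn g)(t)=\lambda^2g(\lambda^2t),\qquad (\up g)(t)=\lambda g(t/\lambda^2).
\]
On corresponding time intervals,
\begin{equation}\label{scal}
\|\dn g\|=\lambda\|g\|,\quad \|\dn g\|_*\le\lambda\|g\|_*,\quad
\|\up g\|=\lambda^2\|g\|,\quad \|\up g\|_*\le\lambda^{1/2}\|g\|_*,\quad\|\up g\|_1\le\|g\|_1 .
\end{equation}
Set $R=100\lambda^{-2}$, $c=1/(2R)$, $K_0=\lambda^{-2}$ and $K=\lambda^{-3}$.

\subsection{The breaker}

Let $\av\cdot$ be the mean over $y\in\mathbb R/\mathbb Z$. Fix a smooth function $\mu(y)\ge1$ with $\av{1/\mu}\ge0.99$ and $\av\mu=2R$. For $\vk\ge1$ and signals $\xi,G$, consider
\begin{equation}\label{lane}
\partial_tu+\xi(t)\partial_yu=\vk(G(t)-\mu u),\qquad u|_{t=0}=0 .
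\end{equation}
Integration along characteristics shows that $\|\av u\|\le\|G\|$. It also bounds $\|\av u\|_1$, and the $L^2\cap L^\infty$ norm of $t\mapsto\|u(t)\|_{C^j}$ for each $j$, by $C_{\vk}\|G\|$. These bounds do not depend on $\xi$.

Given a Lipschitz function $\varphi$ and a current $J$, we couple \eqref{lane} with
\begin{equation}\label{brk}
\xi=\varphi(G),\qquad cG+\av u=J,
\end{equation}
and write $G=\Br_\varphi J$. Testing \eqref{lane} with $u$ gives $c\|G\|\le\|J\|$. Hence the solution, obtained by Picard iteration, is global, and $\|\Br_\varphi J\|_*\le C_\vk\|J\|_*$ uniformly in $\varphi$. Let $\varphi_0$ be odd and Lipschitz, equal to $0$ on $[0,1]$ and to $\Lambda$ on $[1.05,\infty)$. The \emph{breaker} is $\Br=\Br_{\varphi_0}$. Its resistance is about $1$ until the current reaches about $1$, and is $R$ afterwards.

\begin{lemma}[Switching]\label{switch}
For $\vk$ large and then $\Lambda$ large, the following holds whenever $\|J\|_*\le K$. Let $G=\Br J$, let $t'$ be the first time at which $|J|=0.9$, and let $\tau$ be the first time at which $G=1.1$.
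\begin{enumerate}
\item[(a)] Up to $t'$ we have $|G|<1$ and $\|G-J/c_1\|\le\lambda\|J\|_*$, where $c_1=c+\av{1/\mu}\in[0.99,1.01]$.
\item[(b)] If $t\le\tau$ and $J\ge0.8$ on $[t',t]$, then $|G|\le1.1$ and $J\le1.2$ on $[t',t]$.
\item[(c)] If $t\le\tau+1$ and $J\ge0.01$ on $[\tau,t]$, then $\|G-RJ\|_{L^2(\tau,t)}\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) While $|G|\le1$ the system is linear, and $G$ is obtained from $J$ by the causal multiplier $(c+\av{(\mu+i\omega/\vk)^{-1}})^{-1}$. This differs from $1/c_1$ by at most $C_\lambda\min(1,|\omega|/\vk)$. So $G-J/c_1$ is $O(\vk^{-1/4}\|J\|_*)$ in $L^2\cap L^\infty$, and (a) follows by continuity. In the same way $u-G/\mu=O(\vk^{-1/4})$, so $u(t')>0$ if $J(t')=0.9$.

(b) The maximum principle gives $u\le1.1$, and thus $J\le1.1(1+c)\le1.2$. Suppose that $G$ first reaches $-c/10$ at a time $s'\in[t',t]$, and let $s<s'$ be its last zero. Then $u\ge-c/10$ on $[t',s']$. On $[s,s']$ we have $\av u\ge J\ge0.8$, so $\av{\mu u}\ge0.7$ and $\av u'\le-0.7\vk$. Therefore
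\[
-c^2/10=cG(s')-cG(s)\ge-CK(s'-s)^{1/4}+0.7\vk(s'-s),
\]
which is impossible for large $\vk$.

(c) While $G\ge1.05$ we have $\xi=\Lambda$, and the integral of $\mu-\av\mu$ along any arc of a characteristic is $O(1/\Lambda)$. Hence $\av u=q+O(1/\Lambda)$ uniformly, where $q'=\vk(G-2Rq)$ and $q(\tau)=\av u(\tau)$. By \eqref{brk}, $q'=2R\vk(J-2q)+O(1/\Lambda)$. As $J$ is H\"older continuous, solving this equation gives
\[
G=(1-e)RJ+1.1\,e+o(1),\qquad e=\exp(-4R\vk(t-\tau)),
\]
uniformly as $\Lambda\to\infty$ and then $\vk\to\infty$. Since $RJ\ge1.1$, the condition $G\ge1.05$ persists, and (c) follows.
\end{proof}

We fix such $\vk$ and $\Lambda$.

\begin{lemma}[Stability]\label{stab}
(i) Let $\|J\|\le K$ and $G_0=\Br_\varphi J$. Let $(u,\xi,G)$ solve \eqref{lane} with $cG+\av u=J+e$. Suppose that $|\xi-\varphi(G_0)|\le\theta+|\xi_1|$, where $\theta$ is a constant and $\|\xi_1\|\le\Lambda_1\|G-G_0\|$ on every initial time interval. Then
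\[
\|G-G_0\|\le C(\Lambda_1)\big(\|e\|+\theta\|J\|\big).
\]
(ii) If $\|J_1\|,\|J_2\|\le K$ and $(J_1-J_2)'+\Br J_1-\Br J_2=e$, then $\|\Br J_1-\Br J_2\|+\|J_1-J_2\|_1\le C\|e\|$.

The constants also depend on $\lambda$ and $\vk$, and in (ii) on $\varphi_0$.
\end{lemma}

\begin{proof}
Let $u_0$ correspond to $G_0$, and set $\tilde u=u-u_0$, $\tilde G=G-G_0$. Then
\[
\frac1{2\vk}\av{\tilde u^2}'+\av{\tilde u^2}+c\tilde G^2\le e\tilde G+(\theta+|\xi_1|)\av{(\partial_yu_0)^2}^{1/2}\av{\tilde u^2}^{1/2}.
\]
We integrate in time and use Young's inequality. Since $\int\av{(\partial_yu_0)^2}dt\le C\|J\|^2$, Gronwall's inequality gives (i).

In (ii) the term $e\tilde G$ is replaced by $\tilde J\tilde G=\tilde Je-\frac12(\tilde J^2)'$, where $\tilde J=J_1-J_2=c\tilde G+\av{\tilde u}$. The same argument applies with $\theta=0$.
\end{proof}

\subsection{The cascade}

Each stage is a bridge with input nodes $a,b$ and output nodes $a',b'$. The edges $a\to a'$ and $b'\to b$ are unit inductors, with currents $I_1$ and $I_2$. The edges $a'\to b$ and $a\to b'$ are breakers, with voltages $G_1$ and $G_2$. The output of a stage is the input of the next. For stages $0\le k\le N$, the input voltages $P_k$ and the load currents $\ell_k$ are given by
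\begin{equation}\label{chain}
P_{k+1}=\dn(G_{k,1}+G_{k,2}-P_k),\qquad
\ell_k=\up(I_{k+1,1}+I_{k+1,2}-\ell_{k+1}),\qquad\ell_N=0 .
\end{equation}
For $n\ge0$ we use the weights $\beta_k=\min(1,\lambda^{3(k-n)/4})$.

\begin{definition}[Approximate circuit]\label{circ}
Signals $P_k,G_{k,i}\in L^2_{\rm loc}$ and $I_{k,i}\in H^1_{\rm loc}$ obeying \eqref{chain} form an \emph{$\eps$-circuit with source $E$} if the following holds for every $n$. Up to any time at which
\begin{equation}\label{Vn}
\|P_k\|,\ \|G_{k,i}\|\le K_0\beta_k\qquad(0\le k\le N,\ i=1,2),
\end{equation}
one has $\|I_{k,i}-\ell_k\|_*\le K\beta_k$, $\|P_0-E\|\le\eps$, and
\[
\|I_{k,i}'-P_k+G_{k,i}\|\le\eps\beta_k,\qquad\|G_{k,i}-\Br(I_{k,i}-\ell_k)\|\le\eps\beta_k .
\]
\end{definition}

Write $I_k=I_{k,1}$, $J_k=I_k-\ell_k$ and $G_k=\Br J_k$. Let $\tau_k$ be the first physical time at which $G_k=1.1$, and put $\tau_{-1}=0$.

\begin{proposition}\label{cascade}
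There is $\eps>0$, independent of $N$, with the following property. Consider an $\eps$-circuit with $\|E\|\le15$ and with $\|E-200e^{-100t}\mathbf 1_{t>0}\|\le\lambda$ up to $\tau_0$. Then for $0\le n\le N$,
\[
0.003\,\lambda^{2n}\le\tau_n-\tau_{n-1}\le0.02\,\lambda^{2n},
\]
the bounds \eqref{Vn} hold up to $\tau_n$, and the value $a_n$ of $I_n$ at $\tau_n$ lies in $[0.79,1.21]$.
\end{proposition}

\begin{proof}
In this proof all constants $C$ and $O(\cdot)$ are absolute. We use induction on $n$ and a continuity argument in $t\in[\tau_{n-1},\tau_n]$. Assume that $t-\tau_{n-1}\le0.025\lambda^{2n}$ and that, up to $t$:
\begin{itemize}
\item \eqref{Vn} holds, and $|I_{k,i}|\le2$ for all $k,i$;
\item $J_k\ge0.01$ after $\tau_k$ for $k<n$, and $|J_k|\le0.9$ for $k>n$;
\item $J_n\ge-0.5$, and $J_n\ge0.8$ after it first reaches $0.9$.
\end{itemize}
We show that all these inequalities are then strict. They imply $|\ell_k|\le5\lambda$, and $t-\tau_{k-1}\le0.03\lambda^{2k}$ for $k\le n$. By Lemma~\ref{stab}(ii) we can choose $\eps$ so that
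\[
\|G_{k,i}-G_k\|+\|I_{k,i}-I_k\|_1+\|I_k'-P_k+G_k\|\le\lambda\beta_k .
\]

\emph{Step 1: the open stages $k<n$.} Suppose that $\|P_k\|\le20$, as is true for $k=0$. In the clock of stage $k$, the time $s$ elapsed since $\tau_k$ is at most $0.03\lambda^2=3/R$. By Lemma~\ref{switch}(c), $I_k'+RI_k-R\ell_k$ is $O(1)$ in $L^2$ on this interval. Hence
\[
I_k=a_ke^{-Rs}+O(\lambda),\qquad J_k>0.03,
\]
and $G_k-Ra_ke^{-Rs}$ is $O(1)$ in $L^2$. Before $\tau_k$ we have $\|G_k\|\le1$, by Step 2 of an earlier induction step. Thus $\|G_k\|\le C/\lambda$, and \eqref{chain} gives, with $s$ now in the clock of stage $k+1$,
\begin{equation}\label{pulse}
\|P_{k+1}-200a_ke^{-100s}\mathbf 1_{s>0}\|\le C\lambda .
\end{equation}
In particular $\|P_{k+1}\|\le20$, so the argument applies to all $k<n$.

\emph{Step 2: the charging stage $n$.} Up to $\tau_{n-1}$ we have $\|I_n\|_1+\|G_n\|\le C\lambda$, by Step 3 of the previous induction step. Afterwards $|G_n|\le1.1$ and $J_n\le1.2$ by Lemma~\ref{switch}(a),(b), so $\|G_n\|\le1$. We use \eqref{pulse}, with $a_{-1}=1$ if $n=0$. The pulse exceeds $7$ on $[0,0.03]$, so $J_n$ is increasing up to an error $O(\lambda)$. This improves both assumptions on $J_n$. Moreover,
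\[
1.58(1-e^{-100s})-1.1s-C\lambda\le J_n\le244s+C\lambda .
\]
The left side exceeds $1.2$ at $s=0.02$, and the right side is below $0.8$ for $s\le0.003$. This gives the bounds for $\tau_n$ and $a_n$.

\emph{Step 3: the quiet stages $k>n$.} By Lemma~\ref{switch}(a), $I_k'+I_k/c_1=P_k+e_k$ with $\|e_k\|\le C(\|\ell_k\|_*+\lambda\|I_k\|_1+\lambda\beta_k)$. Therefore
\[
x_k:=\|P_k\|+\|G_k\|+\|I_k\|_1\le C(\|P_k\|+\|\ell_k\|_*+\lambda\beta_k).
\]
Let $X=\max_{k>n}x_k/\beta_k$. By \eqref{scal}, \eqref{chain} and Step 2, $\|\ell_k\|_*\le C\lambda^{1/2}(1+X)\beta_k$ and $\|P_k\|\le C\lambda^{1/4}(1+X)\beta_k$. Hence $X\le C\lambda^{1/4}$. This improves the remaining assumptions and gives $x_{n+1}\le C\lambda$.
\end{proof}

\section{Periodic Channels as Circuit Elements}\label{s3}

In this section $f_0=0$. We first show that any periodic channel acts as an inductor when it is wide and as a resistor when it is narrow. We then construct one that acts as a breaker.

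On a portion $D$ of a basin whose dimensions are comparable to $\rho$, we use the scale-invariant norms
\[
|F|_D=\rho^{1/2}\|F\|_{L^2((0,t)\times D)},\qquad
[v]_D=|\partial_tv|_D+|\nabla^2v|_D+\rho^{-1}|\nabla v|_D,\qquad
\{v\}_D=\big\|\rho^{1/2}|\nabla v|_z\big\|_{L^4_{t,x}} .
\]
By Lemma~\ref{A1}, $|B(v,v')|_D\le C\{v\}_D\{v'\}_D$ and $\{v\}_D\le C[v]_D$.

\subsection{Cell flows}

A \emph{cell} is a cylinder $\mathcal C=\omega\times(-A,0)$. Its base $\omega$ is a strip, periodic in $x_1$ with period $l$, from whose interior finitely many disjoint closed discs have been removed. We require a band around $x_1=0$ to be free of discs. A \emph{cell flow} is a strong solution of
\[
\partial_tv+B(v,v)-\Delta v+\nH\pi=0,\qquad v(0)=0,
\]
with \eqref{BC}, such that $v$ and $\nH\pi$ are periodic. Let $Q(t)$ be its flux through a cross-section, and let $G(t)=\pi(x,t)-\pi(x+le_1,t)$ be its pressure drop. We denote by $\PP$ and $A_0$ the $L^2$ projection and the Stokes operator associated with the subspace of $V$ of zero flux.

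\begin{lemma}\label{cell}
For every signal $Q\in H^1$ there is a unique cell flow $v_Q$ with flux $Q$; we denote its drop by $\Gc Q$. If either $a=\|Q\|_1$ or $a=\|\Gc Q\|$ is at most $K'$, then
\[
[v_Q]_{\mathcal C}+|\nH\pi|_{\mathcal C}+\|Q\|_1+\|\Gc Q\|\le C(K')\,a .
\]
\end{lemma}

This is the regularity theorem of \cite{CT,KZ} for a cell; the proof is in Appendix~\ref{aB}.

For $\rho>0$ put $Q^\rho(t)=\rho^{-1}Q(\rho^2t)$, so that $\|(Q^\rho)'\|=\|Q'\|$ and $\|Q^\rho\|=\rho^{-2}\|Q\|$. The flow with flux $Q$ in the dilated cell $\rho\mathcal C$ is $\rho^{-2}W_\rho(\cdot/\rho,t)$, where $W_\rho=\rho\,v_{Q^\rho}(\cdot,t/\rho^2)$ has flux $Q$ and solves
\begin{equation}\label{Wrho}
\partial_tW_\rho+\rho^{-3}B(W_\rho,W_\rho)-\rho^{-2}\Delta W_\rho+\nH\pi_\rho=0\quad\text{in }\mathcal C .
\end{equation}
The physical pressure is $\pi_\rho/\rho$, and its drop is $\Gc_\rho Q=\rho^{-2}(\Gc Q^\rho)(\cdot/\rho^2)$. Set $[W]_\rho=\|\partial_tW\|_{L^2L^2}+\rho^{-2}\|W\|_{L^2H^2}$. Let $\nH\phi$ be the potential flow in $\mathcal C$ with unit flux, and let $\gamma>0$ be the increment of $\phi$ over one period.

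\begin{lemma}\label{limits}
Let $\|Q\|_1\le K'$.
\begin{enumerate}
\item[(i)] If $\sigma\le\rho\le\rho'\le2\rho$, then $[W_\rho]_\rho+|\nH\pi_\rho|_{\mathcal C}\le C\|Q\|_1$ and
\[
[W_\rho-W_{\rho'}]_\rho+|\nH(\pi_\rho-\pi_{\rho'})|_{\mathcal C}\le C\log(\rho'/\rho)\|Q\|_1,\qquad C=C(K',\sigma).
\]
\item[(ii)] For each $\delta>0$ there is a smooth $\Phi\in V$ with unit flux, satisfying \eqref{BC}, such that for all $\rho\ge\rho_0(\delta,K')$,
\[
[W_\rho-Q\Phi]_\rho+|\nH\pi_\rho+Q'\nH\phi|_{\mathcal C}+\{v_{Q^\rho}\}_{\mathcal C}+\|\rho\,\Gc_\rho Q-\gamma Q'\|\le\delta\|Q\|_1 .
\]
\item[(iii)] $\|\Gc Q-Z(\partial_t)Q\|\le C(K')\|Q\|_1^2$, where $Z$ is holomorphic on $\operatorname{Re}s\ge0$ and satisfies
\[
\operatorname{Re}Z(s)\ge Z(0)>0,\qquad |Z(s)|\ge|s|/C,\qquad|Z(s)-Z(0)|\le C|s| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first bound is Lemma~\ref{cell} for $Q^\rho$. The difference has zero flux. By \eqref{Wrho}, it solves a linearized equation with a source of size $C\log(\rho'/\rho)\|Q\|_1$ in $L^2L^2$. After rescaling to $\rho=1$, we apply maximal regularity for $A_0$ and Lemma~\ref{A2}. The pressure is then estimated from the equation.

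(ii) Every $\Phi\in V$ with unit flux equals $\PP\Phi+\nH\phi$. By density we can choose a smooth $\Phi$ with $\|\PP\Phi\|_{L^2}\le\delta'$. The field $y=v_{Q^\rho}-Q^\rho\Phi$ solves
\[
\partial_ty+A_0y=\PP\big(-(Q^\rho)'\Phi+Q^\rho\Delta\Phi-B(v_{Q^\rho},v_{Q^\rho})\big).
\]
Since $\{Q^\rho\Phi\}_{\mathcal C}\le C_\Phi\rho^{-3/2}\|Q\|_1$, we get $[y]_{\mathcal C}\le C\delta'\|Q\|_1+C[y]_{\mathcal C}^2$ for large $\rho$. If $\delta'K'$ is small, continuity in time gives $[y]_{\mathcal C}\le2C\delta'\|Q\|_1$. The other three bounds follow from this and the equation.

(iii) The difference between $v_Q$ and the linear flow with flux $Q$ is $O(\|Q\|_1^2)$. Let $v_s$ solve $(s-\Delta)v_s+\nH\pi=0$ with unit flux, and let $Z(s)$ be its drop. Then $C^{-1}\le\|v_s\|_{L^2}\le C$. Testing with $\bar v_s$ and with $v_0$ gives
\[
Z(s)=s\|v_s\|_{L^2}^2+\|\nabla v_s\|_{L^2}^2=s\int_{\mathcal C} v_s\cdot v_0+Z(0).
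\]
The three inequalities follow, because $v_0$ minimizes $\|\nabla v\|_{L^2}$ among fields of unit flux.
\end{proof}

\subsection{Construction of a hydraulic breaker}

\begin{proposition}\label{hyd}
For every $\eps>0$ there are $\eps_0>0$, a cell, and units of flux and pressure with the following property. Let $0<\beta\le1$, and consider a cell flow with flux $Q$ and drop $G$, where $\|G\|\le2K_0\beta$. Then $\|Q\|\le2\|G\|$, and
\[
\|J\|_*\le K\beta,\quad\|cG+Q-J\|\le\eps_0\beta\qquad\Longrightarrow\qquad\|G-\Br J\|\le\tfrac12\eps\beta .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the control law.} The closed span of the functions $\kappa g/(1+\kappa^2g^2)$, $\kappa>0$, on a compact interval contains all odd monomials in $g$, as one sees by expanding in $\kappa$. Hence it contains $\varphi_0$. The signals $\Br_\varphi J$ are bounded uniformly in $\varphi$. By Lemma~\ref{stab}(i), with $\Lambda_1=\operatorname{Lip}\varphi_0$, we can therefore fix
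\[
\varphi(g)=\sum_{j=1}^{j_0}\frac{b_j\kappa_jg}{1+\kappa_j^2g^2}\qquad\text{with}\qquad\|\Br_\varphi J-\Br J\|\le\tfrac14\eps\beta .
\]
For large $m$ put $\bar m=(m+\vk\av\mu)/2$, and define $\xi=\Xi_mG$ by
\[
g'=m(G-g),\qquad\Theta_j'=m\big(1-(1+i\kappa_jg)\Theta_j\big),\qquad
\xi'=-\bar m\Big(\xi+\sum_j b_j\operatorname{Im}\Theta_j\Big),
\]
with $g=\xi=0$ and $\Theta_j=1$ initially. Then $|\Theta_j|\le1$. Consequently $\Xi_m$ is causal and Lipschitz in $L^2$, with constant $\sum|b_j|\kappa_j$ independent of $m$. Duhamel's formula shows that $\sup|\Xi_mG_0-\varphi(G_0)|\to0$ as $m\to\infty$, uniformly for $G_0$ bounded in $C^{1/4}$.

We claim that for each $\theta>0$ and each large $m$ there is a cell in which
\begin{equation}\label{goal}
\|Q-\av u\|\le\theta\|G\|,\qquad\text{where $u$ solves \eqref{lane} with }\sup|\xi-\Xi_mG|\le\theta .
\end{equation}
The proposition follows from \eqref{goal} and Lemma~\ref{stab}(i), applied with $G_0=\Br_\varphi J$ and $\xi_1=\Xi_mG-\Xi_mG_0$.

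\emph{Step 2: layered solutions.} We consider the planar Euler equations with a friction coefficient $\hat\mu(x)\ge1$,
\begin{equation}\label{EB}
\partial_tU+U\cdot\nabla U+\hat\mu U+\nabla\pi=\vk Ge_1,\qquad\nabla\cdot U=0 .
\end{equation}
The medium consists of bands parallel to the $x_1$ axis, with a common mean transverse velocity $\vartheta(t)$. Let $\eta>0$ be small and $d=\eta^2/\bar m$.

Half of the area is occupied by \emph{lanes}, where $\hat\mu=\vk\mu(x_2/d)$. There $U=(u(x_2/d,t),\vartheta)$ solves \eqref{EB}, with a pressure depending on $(x_2,t)$, if $u$ solves \eqref{lane} with $\xi=\vartheta/d$.

The rest is shared equally by $j_0$ \emph{control bands}. In band $j$ let
\[
\varsigma_j=\operatorname{sgn}b_j,\quad \mathbf t_j=\tfrac{(1,\varsigma_j)}{\sqrt2},\quad \mathbf n_j=\tfrac{(1,-\varsigma_j)}{\sqrt2},\quad
k_j=\frac{\sqrt2m^2\kappa_j}{\vk},\quad \alpha_j^2=\frac{8j_0\kappa_j|b_j|}{\vk},
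\]
and take $\hat\mu=m(1+\eta\alpha_j\cos k_js)$ with $s=\mathbf n_j\cdot x$. Put $\bar U_j=(U_j(t),\vartheta(t))$ and $U=\bar U_j+T_j(s,t)\mathbf t_j$, where $T_j$ has mean zero in $s$. This solves \eqref{EB}, with a pressure that is a multiple of $x_2$ plus a periodic function of $s$, provided that
\begin{gather*}
\partial_tT_j+(\bar U_j\cdot\mathbf n_j)\partial_sT_j+mT_j=-m\eta\alpha_j\cos(k_js)\,(\bar U_j\cdot\mathbf t_j+T_j)+D_j,\\
U_j'+mU_j+D_j/\sqrt2=\vk G .
\end{gather*}
Here $D_j$ is the mean of $m\eta\alpha_j\cos(k_js)T_j$. We close the system by requiring the transverse pressure gradient to have zero average over all bands:
\begin{equation}\label{trans}
\vartheta'+\bar m\vartheta+\frac1{2\sqrt2j_0}\sum_j\varsigma_jD_j=0 .
\end{equation}

For small $\eta$, integration along characteristics gives $T_j=O(\eta)$ and $D_j,\vartheta=O(\eta^2)$, uniformly in time. In particular the solution is global, and $U_j=\vk g/m+O(\eta^2)$. Define $\zeta_j$ by
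\[
\zeta_j'+m(1+i\kappa_jg)\zeta_j=\vk g/(\sqrt2m),\qquad\zeta_j(0)=0 .
\]
Then $1-ik_j\zeta_j=\Theta_j$ and $T_j=-m\eta\alpha_j\operatorname{Re}(\zeta_je^{ik_js})+O(\eta^2)$. It follows that
\[
D_j=\frac{\eta^2\alpha_j^2\vk}{2\sqrt2\kappa_j}\operatorname{Im}\Theta_j+O(\eta^3).
\]
Inserting this in \eqref{trans} gives $\xi=\vartheta/d=\Xi_mG+O(\eta)$. The mean longitudinal velocity $q$ satisfies $\|2q-\av u\|\le2\vk m^{-1}\|G\|$. We fix $m$ large and then $\eta$ small. In each band, $U$, $\partial_tU$, $\nabla\pi$ and their spatial derivatives up to order three are bounded by a function $\Gamma(t)$ with $\|\Gamma\|\le C\|G\|$. Also $\sup_t\|U\|_{C^2}\le C\|G\|$.

\emph{Step 3: pasting.} We take integers $1\ll R_1\ll R_2\ll R_3$ and work with stream functions.

First, stack the bands with period $R_1$ in $x_2$. The stream function and the pressure are each the sum of a continuous piecewise linear part and a bounded oscillating part. We smooth the former at unit scale and cut off the latter within unit distance of the interfaces. The result is the uniform flow $(q,\vartheta)$ plus a field whose stream function is $O(R_1\Gamma)$. By \eqref{trans}, the pressure is also $O(R_1\Gamma)$.

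Next, alternate this medium with its mirror image under $x_2\mapsto-x_2$, in slabs of width $R_2$ in $x_1$. We cut off the $O(R_1\Gamma)$ parts over a distance $R_1$ from the new interfaces and smooth the jumps between $(q,\pm\vartheta)$. The result is periodic in $x_1$ and differs from $qe_1$ by a field whose stream function is $O(R_2\Gamma)$.

Finally, restrict to $|x_2|<R_3$. We cut off this difference and the pressure over a distance $R_2$ from the sides, and cut off $qe_1$ over a unit distance. We also smooth $\hat\mu$ near the interfaces, keeping $\hat\mu\ge1$.

Each cutoff varies over a length comparable to the size of the function being cut. So the resulting field $U=\nabla^\perp\Psi$ satisfies
\[
\|U\|_{C^2}+\|\partial_tU\|_{C^1}\le C\Gamma,\qquad\sup_t\|U\|_{C^2}\le C\|G\|,
\]
with $C$ independent of the $R_i$. It solves \eqref{EB} except on an area fraction $O(R_1^{-1}+R_1/R_2+R_2/R_3)$, where the residual is $O(\Gamma)$.

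In the rest of this proof spatial integrals are normalized by the area of the strip. Given $\theta'>0$, we fix the $R_i$ and a viscosity $\nu>0$ so that the residual and $\nu\Delta U$ are at most $\theta'\|G\|$ in $L^2L^2$, and the mean of $U\cdot e_1$ is within $\theta'\|G\|$ of $q$ in $L^2$.

\emph{Step 4: islands.} This step follows \cite{CM,All}. Divide the strip into squares of small side $\iota$ with centers $x_i$. From each square remove the disc of center $x_i$ and radius $r_i=\iota e^{-l_i}$, where $l_i=4\pi\nu/(\iota^2\hat\mu(x_i))$. This defines $\omega$. With $r=|x-x_i|$, put
\[
\Sigma_i=\frac1{l_i}\Big(\log\frac r{r_i}-\frac12+\frac{r_i^2}{2r^2}\Big).
\]
Write $\Psi=\Psi(x_i)+\Psi_1+\Psi_2$, where $\Psi_1$ is the linear Taylor term. Let $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac13,\infty)$, and define in each square
\[
U^\iota=\nabla^\perp\big(\Psi+\chi(r/\iota)(\Sigma_i-1)\Psi_1-\chi(r/\iota^2)\Psi_2\big).
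\]
Then $U^\iota=0$ on $\partial\omega$. As $\iota\to0$, the differences $U^\iota-U$ and $\partial_t(U^\iota-U)$ are $o(1)\|U\|_{C^1}$ and $o(1)\|\partial_tU\|_{C^1}$ in $L^4$. The last corrector is $o(\Gamma)$ in $H^1$.

The field $\nabla^\perp(\Sigma_i\Psi_1)$ is the exact Stokes flow past the disc, with drag $4\pi\nu U(x_i)/l_i=\iota^2\hat\mu(x_i)U(x_i)$. For $r\approx\iota$ we have $\Sigma_i-1=O(\iota^2)$, and the Stokes pressure is $O(\iota\Gamma)$; we cut it off with $\chi(r/\iota)$. So the Stokes operator applied to the first corrector gives a force that is $O(\Gamma)$, and whose integral over the square equals the drag. This force differs from $\hat\mu U$ by $O(\iota\Gamma)$ in $H^{-1}$. Hence, in $\omega$,
\begin{equation}\label{Ui}
\partial_tU^\iota+U^\iota\cdot\nabla U^\iota-\nu\Delta U^\iota+\nabla\pi^\iota=\vk Ge_1+\mathcal R_1+\mathcal R_2,
\end{equation}
with $\|\mathcal R_1\|_{L^2L^2}\le2\theta'\|G\|$ and $\|\mathcal R_2\|_{L^2H^{-1}}=o(1)\|G\|$. Moreover, since $\hat\mu\ge1$, radial integration from the discs gives, for small $\iota$,
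\begin{equation}\label{poin}
\|y\|_{L^2}^2\le C\nu\|\nabla y\|_{L^2}^2\qquad(y\in H^1_0(\omega)),
\end{equation}
with an absolute constant.

\emph{Step 5: the third dimension.} Let $v$ solve the primitive equations in $\omega\times(-1,0)$ with horizontal viscosity $\nu$, vertical viscosity $\nu_z$, periodic pressure and force $\vk Ge_1$. The energy identity bounds $\sup\|v\|_{L^2}^2+\int(\nu\|\nH v\|_{L^2}^2+\nu_z\|\partial_zv\|_{L^2}^2)$ by $C\|G\|^2$.

Following \cite{Kato}, we test the equation with $U^\iota$ cut off in a bottom layer of thickness $\nu_z^{3/4}$. In this layer $|w|_z\le C\nu_z^{3/4}|\nH v|_z$ and $|v|_z\le C\nu_z^{3/4}|\partial_zv|_z$. Thus the cutoff changes the nonlinear term by $O(\nu_z^{1/4})\|G\|^2$. The vertical viscous term is $O(\nu_z^{1/8})\|G\|^2$, and the other changes are smaller. Combining this identity with the energy identity and \eqref{Ui}, we find for $y=v-U^\iota$
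\[
\frac12\|y(t)\|_{L^2}^2+\nu\int_0^t\|\nH y\|_{L^2}^2\le-\int_0^t\!\!\int\big(y\cdot\nH U^\iota+\mathcal R_1+\mathcal R_2\big)\cdot y+C_\iota\nu_z^{1/8}\|G\|^2 .
\]
There is no term in $w$, because $U^\iota$ does not depend on $z$. Integration by parts and Ladyzhenskaya's inequality on each level show that replacing $\nH U^\iota$ by $\nH U$ costs $o(1)\int\|\nH y\|_{L^2}^2$. By \eqref{poin} and Gronwall's inequality with coefficient $C\Gamma^2$,
\[
\|y\|_{L^2L^2}\le C\theta'\|G\|
\]
once $\iota$ and then $\nu_z$ are small. Here $C$ does not depend on $\theta'$, $\nu$ or the $R_i$. This gives \eqref{goal}, with $Q$ equal to twice the mean longitudinal velocity.

Dividing horizontal lengths and velocities by $\sqrt\nu$, and vertical ones by $\sqrt{\nu_z}$, turns $v$ into a cell flow with unit viscosity. Its flux and drop are fixed positive multiples of $Q$ and $G$.
\end{proof}

From now on flux and pressure are measured in these units. This multiplies $\gamma$ and $Z$ by a positive constant.

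\section{Networks of Long Channels}\label{s4}

\subsection{The basin}

Fix a cell. A \emph{pattern} is a finite connected plane multigraph with vertices $a,b,a',b'$, drawn in the annulus $\{\lambda<|x|<1\}$. We require that $a,b$ can be joined to $(\pm1,0)$, and $a',b'$ to $(\pm\lambda,0)$, without crossings. Each oriented edge $e$ carries two numbers $\sigma_e,\alpha_e>0$.

Stage $k$ is the pattern dilated by $\lambda^k$. Its vertices $a',b'$ are identified with $a,b$ of stage $k+1$. We draw each resulting vertex as a finite tree of smooth arcs with T-shaped branch points, called a \emph{node}. The input nodes of stage $0$ are joined by an extra arc, the \emph{source arc}. We enlarge this self-similar picture so that each edge $e$ contains a straight segment longer than $\alpha_e\sigma_el$, and then enlarge it by a factor $L\gg1$.

Next we define a width $\rho$ along the graph. It depends on a parameter $\rho_*\gg1$, chosen before $L$. In the units of a stage, each edge has a straight \emph{throat} of $\lfloor\alpha_eL\rfloor$ periods on which $\rho=\sigma_e$. On either side there is a straight \emph{horn} of $O(L^{1/2})$ periods on which $\rho$ increases to $\rho_*$. On the remaining \emph{wide part} we take $\rho=\rho_*$, except that $\rho$ decreases to $\lambda\rho_*$ along the two arcs leading to the next stage.

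Parametrize the arcs by $y_1$, with arclength element $\rho\,dy_1$. We can arrange that the derivatives in $y_1$ of $\log\rho$ and of the unit tangent, up to any fixed order, are $O(L^{-1/2})$. The basin is the image of the maps
\begin{equation}\label{chart}
(y_1,y_2,y_3)\mapsto\big(\text{point}(y_1)+\rho y_2\,\text{normal}(y_1),\ \rho y_3\big).
\end{equation}
On throats and horns, $y$ ranges over copies of the cell. On the wide part it ranges over the same channel without discs. At each branch point we insert a fixed T-junction with rounded corners. Thus $h=A\rho$, and for large $L$ the basin has the properties listed in Theorem~\ref{main}. Let $\Omega_N$ be the smooth basin formed by stages $0,\dots,N$, closed by two fixed caps.

We divide $\Omega_N$ into \emph{blocks}: periods, unit pieces of the wide part, junctions and caps. Up to a similarity, each block is one of finitely many model cylinders, deformed by $O(L^{-1/2})$. Velocities $(v,w)$ are transplanted by the Piola transform of \eqref{chart}. This preserves incompressibility, the flux and \eqref{BC}, and functions independent of $y_3$ are independent of $z$. Let $d(D,D')$ be the number of steps between two blocks. The distances between distinct junctions, and between stages $k$ and $k+2$, tend to infinity with $L$.

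Given a smooth signal $E$ with $\|E\|\le15$, we apply the force $F=LE(t)\nH\chi_0$ on the source arc. Here $\chi_0$ passes from $0$ on the side of $b$ to $1$ on the side of $a$, within one block. Let $v$ be the strong solution in $\Omega_N$ with $v(0)=0$. It exists for all time by \cite{KZ}. We only use its local existence, which follows from Lemmas~\ref{A1} and~\ref{A3} by contraction, since the estimates below control its $H^1$ norm.

Let $Q_e$ be the flux through the edge $e$. The potential of a node is $L^{-1}$ times the mean of $p$ over a fixed block of that node, and $G_e$ is the potential difference along $e$. Both of Kirchhoff's laws hold exactly.

\begin{proposition}[Edge laws]\label{net}
Given a pattern and $\eps_1\in(0,1)$, there are $\rho_*$, $L$ and $f_*>0$ such that the following holds for $|f_0|\le f_*$ and all $N$, $n$ and $E$. Up to any time at which $\|G_e\|\le3K_0\beta_k$ for all edges $e$ of all stages $k$, we have
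\[
\|G_e-\alpha_e\Gc_{\sigma_e}Q_e\|\le\eps_1\beta_k,\qquad\|P_0-E\|\le\eps_1,\qquad[v]_D+|\nH p|_D\le C\beta_k
\]
for all edges $e$ and blocks $D$ of stage $k$. Here $P_0$ is the input voltage of stage $0$, and $C$ is independent of $N$ and $n$.
\end{proposition}

\subsection{Localized Stokes estimates}

Let $V_0$ be the subspace of $V$, on $\Omega_N$, with zero flux through every edge. Let $\PP$ and $A_0$ be the corresponding projection and Stokes operator. The stream function of a field in $V_0$ can be taken to vanish on all the walls other than the discs. This is what makes the pressure act locally.

\begin{lemma}\label{loc}
There are $c_0,C>0$, depending only on the cell, such that the following holds for large $L$.
\begin{enumerate}
\item[(i)] If $\partial_tr+A_0r=\PP F$ and $r(0)=0$, then $[r]_D\le C\sup_{D'}e^{-c_0d(D,D')}|F|_{D'}$.
\item[(ii)] Let $F$ be independent of time and supported in the blocks adjacent to $D$, with $|F|+\rho|\nabla F|\le\rho^{-2}$. For each $\delta>0$ there is $Y\in D(A_0)$, supported within distance $C_\delta$ of $D$, such that
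\[
\rho^{j+1/2}\|\nabla^jY\|_{L^2}\le C_\delta\quad(j\le2),\qquad
\rho^{1/2}\|Y-\PP F\|_{L^2(D')}\le\delta e^{-2c_0d(D,D')} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m>0$ be a weight that varies only across disc-free bands of the channels, with $\rho|\nH m|+\rho^2|\nH^2m|\le Cc_0m$. For large $L$, any fixed power of $\rho$ times $e^{-4c_0d(D,\cdot)}$ is comparable to such a weight.

(i) After a Laplace transform, $(s+A_0)r=\PP F$ with $\operatorname{Re}s\ge0$. We test with $m^2\diamond\bar r$, the solenoidal cutoff defined in \eqref{dia}. This gives
\[
s\|mr\|_{L^2}^2(1+O(c_0))+\|m\nabla r\|_{L^2}^2(1+O(c_0))=O\big(\|mF\|_{L^2}\|mr\|_{L^2}\big).
\]
For small $c_0$ the two terms on the left cannot cancel. Since $\|mr/\rho\|_{L^2}\le C\|m\nabla r\|_{L^2}$, we get $|s|\|mr\|_{L^2}\le C\|mF\|_{L^2}$ and $\|m\nabla r\|_{L^2}\le C\|\rho mF\|_{L^2}$. We apply the second estimate to the weight $m/\rho$. Together with Lemma~\ref{A3}, this yields
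\[
|s|\|mr\|_{L^2}+\|m\nabla^2r\|_{L^2}+\|m\nabla r/\rho\|_{L^2}\le C\|mF\|_{L^2}.
\]
Plancherel's theorem and causality give (i), because $\sum_{D'}e^{-c_0d(D,D')}\le C$.

(ii) Testing $\PP F-F$ with $m^2\diamond\PP F$ gives $\|m\PP F\|_{L^2}\le C\|mF\|_{L^2}$. Locally, $F-\PP F$ is the gradient of a solution of a planar Neumann problem. Hence $\PP F$ is bounded in $H^1$ on each rescaled block. We cut it off at a large distance by \eqref{dia}. We then approximate its stream function by a smooth one that is constant near each wall, and its part of zero vertical mean by a smooth compactly supported field of zero vertical mean. By Rellich's theorem these approximations are uniform.
\end{proof}

\subsection{Proof of Proposition~\ref{net}}

By Lemma~\ref{cell}, the first conclusion implies $\|Q_e\|_1\le K_1\beta_k$, with $K_1$ depending only on the cell and the pattern. By continuity in time we may therefore assume that $\|Q_e\|_1\le2K_1\beta_k$. Below, $C$ depends on the cell and the pattern but not on $\delta$, $\rho_*$ or $L$. The symbol $o(1)$ refers to the limit $L\to\infty$.

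\emph{Step 1: an approximate solution with the true fluxes.} Let $\delta>0$. In each period of a throat or a horn, of width $\rho$, we use the flow $W_\rho$ with flux $Q_e$ and the pressure $\pi_\rho/\rho$. Consecutive flows $W,W'$ are joined across a disc-free band by $W+\chi\diamond(W'-W)$. The pressures are joined with the same cutoff $\chi$, after matching their additive constants. Inside a throat the result is an exact solution. In a horn, Lemma~\ref{limits}(i) and the smallness of the deformation give a residual with $|\cdot|_D=o(1)\beta_k$.

At the end of each horn we pass in the same way to $Q_e\Phi$, with $\Phi$ from Lemma~\ref{limits}(ii), and we cut off the pressure to a constant. In the wide part we use a combination $\sum_eQ_e\Phi_e$ of fixed smooth fields of size $\rho^{-2}$ that carry the fluxes through the nodes and the source arc. On the source arc we take the pressure $LE\chi_0$.

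The gradient $\nH\Pi$ of this approximate pressure is orthogonal to $V_0$, although $\Pi$ may be multivalued. For large $\rho_*$, the residual in the wide part, including the ends of the horns, has the form
\[
\sum_eQ_e'(t)F_e+O(\delta\beta_k).
\]
The fields $F_e$ are smooth and independent of time, with rescaled bounds independent of $\rho_*$ and $L$. Indeed, the viscous and nonlinear terms there carry negative powers of $\rho_*$.

We decompose $F_e$ by a partition of unity and apply Lemma~\ref{loc}(ii) with a sufficiently small tolerance. Summing gives fields $Y_e\in D(A_0)$, and we subtract $\sum_eQ_eY_e$ from the approximation. Call the result $v^a$, and let
\[
\mathcal R=\partial_tv^a+B(v^a,v^a)-\Delta v^a+\nH\Pi-F .
\]
For large $\rho_*$ and then large $L$ we have the following.
\begin{enumerate}
\item[(A)] $\mathcal R=0$ inside the throats, and $|\mathcal R|_D\le C_\delta\beta_k$ everywhere. Moreover $\PP\mathcal R=\PP\mathcal R^0$ with $|\mathcal R^0|_D\le C\delta\beta_k$.
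\item[(B)] $\{v^a\}_D\le C$. Given $\delta_0>0$ and $k$, time can be divided into at most $C(\delta_0)$ intervals, on each of which $\{v^a\}_D\le\delta_0$ for all blocks of stages $k-1$, $k$ and $k+1$.
\end{enumerate}
To see (B), note that the wide part contributes $O(C_\delta\rho_*^{-3/2})$. Horn blocks with $\rho\ge\rho_0(\delta_0)$ are small over the whole time interval, by Lemma~\ref{limits}(ii). For $\rho\le\rho_0(\delta_0)$, Lemma~\ref{limits}(i) reduces the matter to finitely many values of $\rho$, and $\{\cdot\}_D^4$ is an integral in time.

\emph{Step 2: the remainder.} The field $r=v-v^a$ belongs to $V_0$ and solves
\[
\partial_tr+A_0r=-\PP\big(\mathcal R^0+B(v^a,r)+B(r,v^a)+B(r,r)+f_0k\times v\big).
\]
Let $X(t)$ be the maximum of $[r]_D/\beta_k$ over all blocks, where $k$ is the stage of $D$. Fix a block $D$ of stage $k$ and put
\[
X_D(t)=\sup_{D'}e^{-c_0d(D,D')}[r]_{D'} .
\]
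We estimate $X_D$ by Lemma~\ref{loc}(i). Since $\beta$ changes by at most $\lambda^{-3/4}$ per stage, the terms linear in $r$ from stages other than $k-1,k,k+1$ contribute $o(1)X\beta_k$. On these three stages we use (B), with $\delta_0$ determined by the constant in Lemma~\ref{loc}, and Lemma~\ref{A2}. We take $f_*$ so small that the Coriolis term is at most $\delta(1+X)\beta_k$. The result is
\[
X\le C\big(\delta+(\delta+o(1))X+X^2\big).
\]
As $C$ is independent of $\delta$ and $X(0)=0$, continuity gives $X\le C\delta$. The bounds for $[v]_D$ and $|\nH p|_D$ follow.

\emph{Step 3: the voltages.} By the equation and (A), $|\nH(p-\Pi)|_D$ is at most $C\delta\beta_k$ inside the throats and at most $C_\delta\beta_k$ elsewhere. The change of $p-\Pi$ across a block, in $L^2$ of time and in the units of the stage, is at most $C\rho^{-1}|\nH(p-\Pi)|_D$.

A path along $e$ between the reference blocks of its two nodes crosses $\lfloor\alpha_eL\rfloor$ throat blocks, $o(L)$ horn blocks and at most $CL/\rho_*$ wide blocks. Across each throat block, $\Pi$ drops by $\Gc_{\sigma_e}Q_e$. Hence
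\[
\|G_e-\alpha_e\Gc_{\sigma_e}Q_e\|\le\big(C\delta+C_\delta\rho_*^{-2}+o(1)\big)\beta_k .
\]
The source arc is treated in the same way. We choose $\delta$, $\rho_*$ and $L$ in this order. \qed

\section{Realization of the Circuit and Blow-Up}\label{s5}

Take $\eps$ from Proposition~\ref{cascade}, and then $\eps_0$ and the cell from Proposition~\ref{hyd}. We use the following pattern.
\begin{itemize}
\item \emph{Inductors} $a\to a'$ and $b'\to b$, with $\sigma_e=\sigma_0$ and $\alpha_e=\sigma_0/\gamma$. Their fluxes are $I_1,I_2$.
\item \emph{Breaker channels} $a'\to b$ and $a\to b'$, with $\sigma_e=\alpha_e=1$. Their fluxes are $Q_1,Q_2$ and their voltages $G_1,G_2$.
\item In parallel with each breaker channel, a \emph{shunt} of $n_*$ edges with $\sigma_e=\sigma_1$ and $\alpha_e=n_*\sigma_1^3/(cZ(0))$. The total fluxes are $S_1,S_2$.
\item Across the output $a'\to b'$, a \emph{bleeder} of $n_*$ edges with $\sigma_e=\sigma_2$ and $\alpha_e=n_*\sigma_2^3/(c'Z(0))$. Its total flux is $S_0$ and its voltage is $G_0=G_1+G_2-P$.
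\end{itemize}
This is a four-cycle with multiple edges and one diagonal, so it can be drawn as required. The bleeder serves only to keep the fast currents of later stages out of the shunts.

\begin{proposition}\label{real}
Let $K_E>0$. Choose $\sigma_0$ large, then $c'$, $\sigma_1$, $\sigma_2$, $1/n_*$ and $\eps_1$ small, in this order. Then, for every $N$ and every smooth $E$ with $\|E\|\le15$ and $\|E\|_*\le K_E$, the solution in $\Omega_N$ defines an $\eps$-circuit with source $E$.
\end{proposition}

\begin{proof}
Assume \eqref{Vn}, so that Proposition~\ref{net} applies. We omit the stage index where possible. Here $o(\beta_k)$ denotes a term that is as small as we wish, relative to $\beta_k$, after the choice of $\sigma_2$, $n_*$ and $\eps_1$. The constant $C_1$ depends only on the cell, $\lambda$ and $K_E$.

Put $\mathcal Y_\sigma=Z(0)/Z(\sigma^2\partial_t)$. By Lemma~\ref{limits}(iii), its symbol has nonnegative real part and modulus at most $\min(1,C_1/(\sigma^2|s|))$, and it differs from $1$ by at most $C_1\sigma^2|s|$. By Lemma~\ref{cell}, each edge of a shunt or of the bleeder carries a flux that is $O(\beta_k/n_*)$ in $H^1$. Lemma~\ref{limits}(iii) therefore gives
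\begin{equation}\label{res}
S_i=c\,\mathcal Y_{\sigma_1}G_i+o(\beta_k)\quad(i=1,2),\qquad S_0=c'\mathcal Y_{\sigma_2}G_0+o(\beta_k)\qquad\text{in }H^1 .
\end{equation}
Kirchhoff's current law reads
\begin{equation}\label{kir}
I_i=Q_i+S_i+S_0+\tilde\ell,\qquad
\tilde\ell_k=\up(I_1+Q_2+S_2)_{k+1}=\up(I_1+I_2-S_0-\tilde\ell)_{k+1} ,
\end{equation}
with $\tilde\ell_N=0$.

\emph{The inductors.} Since $\|Q_i\|\le2\|\Gc Q_i\|$, equations \eqref{res}, \eqref{kir} and \eqref{scal} give $\|I_i\|\le CK_0\beta_k$ with an absolute $C$. Lemma~\ref{cell}, applied to $Q_i$ and to $I_i^{\sigma_0}$, gives $\|Q_i\|_1+\|I_i\|_1\le C_1\beta_k$. For large $\sigma_0$, Lemma~\ref{limits}(ii) then yields $\|I_i'-P+G_i\|\le\eps\beta_k$. Consequently $\|I_i\|_1+\|\ell\|_*\le CK_0\beta_k\le K\beta_k$.

\emph{The bleeder.} By \eqref{res} and \eqref{kir}, $\|S_0\|_1\le C_1\sigma_1^{-2}\beta_k$. As $\sigma_2\ll\sigma_1$, it follows that $G_0=S_0/c'+o(\beta_k)$ in $L^2$. Set $S^-_k=\dn S_{0,k-1}$ for $k\ge1$, and $S^-_0=c'E$. Then
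\begin{equation}\label{sum}
G_1+G_2=(S_0+S^-)/c'+o(\beta_k)\quad\text{in }L^2 .
\end{equation}
Adding the two current laws and using \eqref{res}, we find, with $\mathcal Y=(c/c')\mathcal Y_{\sigma_1}$,
\[
(2+\mathcal Y)S_0=(I_1+I_2-Q_1-Q_2-2\ell)-2(\tilde\ell-\ell)-\mathcal YS^-+o(\beta_k)\quad\text{in }H^1 .
\]
The causal multipliers $(2+\mathcal Y)^{-1}$ and $\mathcal Y(2+\mathcal Y)^{-1}$ have modulus at most $1$. Also $(\tilde\ell-\ell)_k=-\up(S_0+\tilde\ell-\ell)_{k+1}$. By \eqref{scal}, the quantity $X=\max_k\|S_{0,k}\|_*/\beta_k$ therefore satisfies $X\le C_1+C\lambda^{1/4}X$. Hence $X\le2C_1$. Moreover, $\|S_0\|+\|\tilde\ell-\ell\|\le C_1c'\beta_k$.

\emph{The shunts.} By \eqref{sum} and the bound for $X$,
\[
\|(1-\mathcal Y_{\sigma_1})(G_1+G_2)\|\le C_1\sigma_1^{3/2}\beta_k/c'+o(\beta_k).
\]
The difference $S_1-S_2=I_1-I_2-Q_1+Q_2$ is at most $C_1\beta_k$ in $H^1$, so
\[
\|c(G_1-G_2)-(S_1-S_2)\|\le C_1\sigma_1^2\beta_k+o(\beta_k).
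\]
Thus $S_i-cG_i$ is small in $L^2$, and \eqref{kir} gives
\[
\|c\,\Gc Q_i+Q_i-(I_i-\ell)\|\le\eps_0\beta_k .
\]
Proposition~\ref{hyd} now yields $\|G_i-\Br(I_i-\ell)\|\le\eps\beta_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Dilating the basin by a factor $\varrho$ replaces $f_0$ by $f_0/\varrho^2$. So we may assume $|f_0|\le f_*$.

Choose $E\in C_c^\infty(0,\infty)$ with $\|E-200e^{-100t}\mathbf 1_{t>0}\|_{L^2(\mathbb R)}\le\lambda$. Take $K_E$ large enough to cover $E$ and its cutoffs on the time scale $10^{-3}\lambda^2$. Propositions~\ref{real} and~\ref{cascade} apply to the solution $v^N$ in $\Omega_N$ and give firing times $\tau_k^N$. Along a subsequence, $\tau_0^N\to\tau_0$. We now cut off $E$ smoothly between $\tau_0+10^{-3}\lambda^2$ and $\tau_0+2\cdot10^{-3}\lambda^2$. For large $N$ this does not change $\tau_0^N$, and both propositions still apply.

Along a further subsequence, $\tau_k^N\to\tau_k$ for every $k$. The times $\tau_k$ increase to a finite limit $\Ts$, and
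\begin{equation}\label{time}
\Ts-\tau_k\ge0.003\,\lambda^{2k+2}.
\end{equation}
In particular the force vanishes near $\Ts$.

Every stage has the same number of blocks. So Proposition~\ref{net} and Lemma~\ref{A1} give, uniformly in $N\ge n$,
\[
\sup_{t\le\tau_n^N}\|\nabla v^N\|_{L^2}^2+\int_0^{\tau^N_n}\big(\|\partial_tv^N\|_{L^2}^2+\|v^N\|_{H^2}^2+\|\nH p^N\|_{L^2}^2\big)dt\le C\sum_k\lambda^{-k}\beta_k^2<\infty .
\]
By the Aubin--Lions lemma on each stage, a subsequence converges to a strong solution $v$ in $\Omega$ on every interval $[0,\tau]$ with $\tau<\Ts$, and each flux converges uniformly.

At time $\tau_k$ the flux through an inductor of stage $k$ is at least $C^{-1}\lambda^k$, and the blocks of this inductor have size comparable to $\lambda^k$. Hence
\[
\|\nabla v(\tau_k)\|_{L^2}^2\ge C^{-1}\lambda^{-k},\qquad\|v(\tau_k)\|_{L^\infty}\ge C^{-1}\lambda^{-k}.
\]
With \eqref{time}, these are the stated lower bounds.

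It remains to prove uniqueness. Let $y$ be the difference between another strong solution and $v$. We test its equation with $y$ times a cutoff that passes from $1$ to $0$ within stage $k$, and let $k\to\infty$. The pressure term tends to zero by Poincar\'e's inequality on that stage, which is connected. The other cutoff terms tend to zero because $|y|_z\le C|x|\,|\partial_zy|_z$. Extending $y$ by zero and using Ladyzhenskaya's inequality, we obtain
\[
\frac12\frac d{dt}\|y\|_{L^2}^2+\|\nabla y\|_{L^2}^2\le\Big|\int B(y,v)\cdot y\Big|
\le C\big\|h^{1/2}|\nabla v|_z\big\|_{L^4(M)}\|y\|_{L^2}^{1/2}\|\nabla y\|_{L^2}^{3/2}.
\]
The fourth power of the coefficient has time integral at most $C\sum_D\{v\}_D^4<\infty$. Hence $y=0$.

For the last assertion, take $v_0=v(t_0)$, where $t_0<\Ts$ is any time after the force has ended at which $v(t_0)\in H^2(\Omega)$.
\end{proof}

\appendix
\section{Analytic Tools}\label{aA}

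\begin{lemma}\label{A1}
Let $D$ be a block or a cell. For fields that vanish on the bottom and at time $0$,
\[
|B(v,v')|_D\le C\{v\}_D\{v'\}_D,\qquad\{v\}_D+\rho^{1/2}\sup_t\|\nabla v\|_{L^2(D)}\le C[v]_D .
\]
\end{lemma}

\begin{proof}
By scaling take $\rho=1$. The first bound follows from $\sup_z(|v|+|w|)\le C|\nabla v|_z$. The second follows from the trace theorem in time and the inequality $\||g|_z\|_{L^4}^2\le C\|g\|_{L^2}\|g\|_{H^1}$.
\end{proof}

\begin{lemma}[Time splitting]\label{A2}
If $X_j\le a+\frac12\sum_{i\le j}X_i$ for $1\le j\le j_1$, then $X_{j_1}\le3^{j_1}a$.
\end{lemma}

This is immediate by induction. We apply it with $X_j$ equal to a maximal regularity norm up to time $t_j$, where the coefficients of a linearized equation are small in $\{\cdot\}_D$ on each interval $[t_{j-1},t_j]$.

Let $v\in V$ have zero flux along a channel, and write $\int_{-h}^0v\,dz=\nH^\perp\psi$ with $\psi=0$ on the two sides. If $\chi(x)$ varies only across disc-free bands, we define the solenoidal cutoff
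\begin{equation}\label{dia}
\chi\diamond v=\chi v+\frac{3(h^2-z^2)}{2h^3}\,\psi\,\nH^\perp\chi .
\end{equation}
Its vertical integral is $\nH^\perp(\chi\psi)$, and it inherits \eqref{BC} from $v$. Poincar\'e's inequality across the channel gives $\|\psi\|_{L^2}\le C\rho\|\nH\psi\|_{L^2}$ on each band.

\begin{lemma}[$H^2$ Stokes estimate]\label{A3}
Let $M$ be a smooth bounded domain and let $h>0$ be smooth on $\overline M$. If $v\in V$ is a weak solution of $-\Delta v+\nH p=F$ with $\partial_zv=0$ on $\Gamma_t$, then
\[
\|v\|_{H^2}+\|\nH p\|_{L^2}\le C\|F\|_{L^2}.
\]
The same estimate holds in a cell. In $\Omega_N$, for $v\in V_0$, the weights $m$ of Lemma~\ref{loc}, and large $L$,
\[
\|m\nabla^2v\|_{L^2}\le C\big(\|mF\|_{L^2}+\|m\nabla v/\rho\|_{L^2}\big),
\]
with $C$ depending only on the cell.
\end{lemma}

\begin{proof}
The first statement is the theorem of Ziane \cite{Z}; see also \cite[Theorem~2.1]{GRR}. For the others, pull back a neighborhood of a block to its model and subtract the mean of $p$. Ne\v cas' inequality gives $\|p\|_{L^2}\le C(\|\nabla v\|_{L^2}+\|F\|_{L^2})$ there. We apply the first statement to $\chi\diamond v$ in a fixed smooth cylinder, after subtracting a smooth field carrying the flux if there is one. The deformation contributes $O(L^{-1/2})$ times the $H^2$ norm of $v$ on the neighboring blocks. This is absorbed after summation over the blocks.
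\end{proof}

\section{Auxiliary A Priori Estimates}\label{aB}

\begin{proof}[Proof of Lemma~\ref{cell}]
We follow the scheme of \cite{KZ,HK}. If $Q$ is given, we subtract $Q\Phi$, where $\Phi$ is a fixed smooth field with unit flux, and work with zero flux. If the drop is given, we regard it as a constant force. In both cases, Lemmas~\ref{A1} and~\ref{A3} give a unique local solution by contraction, and it suffices to prove the estimate. All norms below are spatial $L^2$ norms unless indicated, and $C$ may depend on $K'$.

The energy inequality gives $\sup_t\|v\|^2+\int\|\nabla v\|^2\le Ca^2$. Put $X=\|v\|_{L^4}^4$ and $Y=\||v||\nabla v|\|^2$. The vertical mean $\bar v$ solves the planar Stokes system
\[
\partial_t\bar v-\Delta_H\bar v+\nH\pi=-\frac1A\Big(\int_{-A}^0\big(v\cdot\nH v+v\,\nH\cdot v\big)dz+\partial_zv|_{z=-A}\Big).
\]
Its maximal regularity and the trace inequality give
\[
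\int\|\nH\pi\|^2\le C\Big(a^2+\int Y+\int\|\partial_zv\|\,\|\nabla\partial_zv\|\Big).
\]
Next we test the equation with $-\partial_z^2v$, using $\int w\,\partial_zv\cdot\partial_z^2v=-\int(v\cdot\nH\partial_zv)\cdot\partial_zv$. This gives
\[
\frac d{dt}\|\partial_zv\|^2+\|\nabla\partial_zv\|^2\le C\big(Y+\|\nH\pi\|^2\big).
\]
Combining the last two estimates, we obtain
\begin{equation}\label{B1}
\|\partial_zv(t)\|^2+\int_0^t\big(\|\nabla\partial_zv\|^2+\|\nH\pi\|^2\big)\le C\Big(a^2+\int_0^tY\Big).
\end{equation}

Since $\pi$ is independent of $z$,
\[
\int|\nH\pi||v|^3\le C\|\nH\pi\|\,\||v|_z\|_{L^4}\big\|\,||v|^2|_z\big\|_{L^4}\le C\|\nH\pi\|\,\|v\|^{1/2}\|\nabla v\|^{1/2}X^{1/4}Y^{1/4}.
\]
Testing with $|v|^2v$ therefore gives $X'+Y\le\delta\|\nH\pi\|^2+C_\delta\|v\|^2\|\nabla v\|^2X$. For small $\delta$, \eqref{B1} and Gronwall's inequality yield $\int Y\le Ca^2$.

Finally, $\|B(v,v)\|^2\le C\|\partial_zv\|\|\nabla\partial_zv\|\|\nabla v\|\|v\|_{H^2}$. Maximal regularity for the hydrostatic Stokes operator gives
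\[
\|\nabla v(t)\|^2+\int_0^t\big(\|\partial_tv\|^2+\|v\|_{H^2}^2\big)\le Ca^2+C\int_0^t\|\partial_zv\|^2\|\nabla\partial_zv\|^2\|\nabla v\|^2 .
\]
By \eqref{B1} and Gronwall's inequality, $[v]_{\mathcal C}\le Ca$. The flux is a bounded linear functional of $v\in L^2$, and the drop is one of $\nH\pi\in L^2$. This proves the lemma.
\end{proof}

\end{document}
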